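\documentclass[11pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\DeclareMathOperator{\mre}{Re}
\DeclareMathOperator{\hgt}{ht}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{problem}{Problem}

\begin{document}
\title[Pseudomoments as moments of $L$-functions]{Pseudomoments as moments of \\ $L$-functions in the Selberg class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct $L$-functions in the Selberg class, with completely multiplicative coefficients of modulus one, whose moments and maximal size on the critical line can be determined. They satisfy the Farmer--Gonek--Hughes conjecture, and hence the Lindel\"of hypothesis. For every real $k>0$ their $2k$th moment is asymptotic to $\binom{2k}{k}$ times a pseudomoment of the Riemann zeta function. A variant satisfies both the Farmer--Gonek--Hughes conjecture and the Keating--Snaith conjecture for all positive integers $k$. The proofs use the recently established zero-free half-plane for $\zeta(s)$.
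\end{abstract}

\maketitle

\section{Introduction}
For a Dirichlet series $L$ which continues analytically to the critical line and a real number $k>0$, put
\[M_k(T;L)=\frac1T\int_0^T|L(1/2+it)|^{2k}\,dt,\qquad M(T;L)=\max_{0\le t\le T}|L(1/2+it)|.\]
Keating and Snaith \cite{KS} predicted that
\begin{equation}\label{eq:KS}
M_k(T;L)\sim a(k)g(k)(d\log T)^{k^2}
\end{equation}
when $L=\zeta$ and $d=1$. For integers $k$ the constants are
\[a(k)=\prod_p\left(1-\frac1p\right)^{k^2}\sum_{j=0}^\infty\binom{j+k-1}{j}^2p^{-j},\qquad g(k)=\prod_{j=0}^{k-1}\frac{j!}{(j+k)!}.\]
The same formula is expected for a primitive $L$-function of degree $d$, with $a(k)$ formed from its Euler factors \cite{CFKRS}. For $\zeta$ and other primitive $L$-functions, Farmer, Gonek and Hughes \cite{FGH} conjectured that
\begin{equation}\label{eq:FGH}
M(T;L)=e^{(1+o(1))V(T)},\qquad V(T)=\sqrt{\tfrac12\log T\log\log T}.
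\end{equation}

For the zeta function, \eqref{eq:KS} is known when $k=1$ and $k=2$, and the Riemann hypothesis gives an upper bound of the right order for each $k$ \cite{Harper}. Bondarenko and Seip \cite{BS} proved that $\log M(T;\zeta)\gg\sqrt{\log T\log\log\log T/\log\log T}$, and the constant was improved in \cite{BT}. As far as we know, there is no function of positive degree in the Selberg class \cite{Selberg} for which \eqref{eq:FGH}, or an asymptotic formula for all moments, or even the Lindel\"of hypothesis, appears in the literature.

More is known when the functional equation is given up. Let $\TT^\infty$ be the compact group of completely multiplicative functions of modulus one, and let $\EE$ denote integration against its Haar measure. The \emph{pseudomoments} of the zeta function are
\[\cM_k(N)=\lim_{T\to\infty}\frac1T\int_0^T\Big|\sum_{n\le N}n^{-1/2-it}\Big|^{2k}dt=\EE\Big|\sum_{n\le N}\frac{z(n)}{\sqrt n}\Big|^{2k}.\]
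Conrey and Gamburd \cite{CG} showed that for positive integers $k$,
\begin{equation}\label{eq:CG}
\cM_k(N)\sim a(k)\gamma(k)(\log N)^{k^2},
\end{equation}
where $\gamma(k)$ is the volume of the set of non-negative $k\times k$ matrices with all row and column sums at most $1$. By the work of Bondarenko, Heap and Seip \cite{BHS} and Gerspach \cite{Gerspach},
\begin{equation}\label{eq:order}
\cM_k(N)\asymp_k(\log N)^{k^2}
\end{equation}
for every real $k>0$. Brevig and Heap \cite{BH} found that the implied constants have size $\exp(-k^2\log k-k^2\log\log k+O(k^2))$, like those in \eqref{eq:KS}. Aymone, Heap and Zhao \cite{AHZ} extended the lower bound to $k\ll\log N/\log\log N$ and deduced that the largest of $T\log T$ independent copies of the random sum has size \eqref{eq:FGH}. Large values of a single copy along a vertical line are studied in \cite{BN,RDS}.

The series $L(s,z)=\sum_n z(n)n^{-s}$ behind this model is not an $L$-function. For almost every $z$ it converges and has no zeros in $\mre s>1/2$ \cite{Helson}, but the critical line is a natural boundary \cite{SW}. We show that a small change of $z$ at the primes removes this defect while preserving the statistics of the model.

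For $f\in\TT^\infty$, we call $L(s,f)$ an \emph{$L$-function of degree $d$} if, for some $Q>0$, the function $\Lambda(s)=Q^s\Gamma(ds/2)L(s,f)$ extends to an entire function of finite order and
\begin{equation}\label{eq:FE}
\Lambda(s)=\overline{\Lambda(1-\overline s)}.
\end{equation}
Such a function satisfies all the axioms of the Selberg class. Its Euler factors are vertical translates of those of $\zeta$, so its arithmetic factor is $a(k)$.

\begin{theorem}\label{thm:main}
Fix real numbers $A\ge1000$ and $d\ge2A$. For almost every $z\in\TT^\infty$ there is an $f\in\TT^\infty$, with $|f(p)-z(p)|\le p^{-0.48}$ for all primes $p$, such that $L(s)=L(s,f)$ is an $L$-function of degree $d$ with the following properties.
\begin{enumerate}
\item[(a)] For every real $k>0$,
\[M_k(T;L)\sim\frac{\Gamma(2k+1)}{\Gamma(k+1)^2}\,\cM_k(T^A).\]
\item[(b)] The Farmer--Gonek--Hughes formula \eqref{eq:FGH} holds. Moreover, if $\kappa>0$ is fixed and $k=\kappa\sqrt{2\log T/\log\log T}$, then
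\[M_k(T;L)=\begin{cases}T^{\kappa^2+o(1)},&\kappa\le1,\\ T^{2\kappa-1+o(1)},&\kappa\ge1.\end{cases}\]
\item[(c)] Every zero $\sigma+it$ of $L$ with $|t|$ sufficiently large satisfies
\[|\sigma-1/2|\le\sqrt{\log\log|t|/\log|t|}.\]
\end{enumerate}
\end{theorem}

By (a), the results of \cite{BHS,BH,CG,Gerspach} for fixed $k$ become results about the moments of an $L$-function. Brevig and Heap observed that high pseudomoments do not lead to \eqref{eq:FGH}, since $\cM_k(N)^{1/(2k)}$ increases to about $2\sqrt N$. Part (b) locates the point where the true moments separate from them. For the values of $k$ in (b), both $\cM_k(T^A)$ and the right-hand side of \eqref{eq:KS} equal $T^{\kappa^2+o(1)}$. They therefore give the correct exponent precisely when $\kappa\le1$. For $\zeta$ it is shown in \cite{FGH} that \eqref{eq:KS} cannot persist beyond $\kappa=2$.

The constants in (a) differ from those in \eqref{eq:KS}. If $A=d/2$, they agree for $k=1$, but for $k=2$ we get $1/16$ in place of $g(2)=1/12$. Our second result shows that the constants can be raised at will.

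\begin{theorem}\label{thm:KS}
Let $A$ and $d$ be as above, and let $c_k\ge\binom{2k}{k}a(k)\gamma(k)A^{k^2}$ for $k=1,2,\ldots$. Then Theorem~\ref{thm:main} remains true with \textup{(a)} replaced by
\[M_k(T;L)\sim c_k(\log T)^{k^2},\qquad k=1,2,\ldots.\]
In particular, for every $d\ge16000$ there is an $L$-function of degree $d$ which satisfies \eqref{eq:FGH}, and satisfies \eqref{eq:KS} for all positive integers $k$.
\end{theorem}

Both theorems rest on the following result from the recent preprint \cite{OpenAI}:
\begin{equation}\label{eq:QRH}
\zeta(s)\ne0\qquad\text{for}\qquad\mre s>7/8.
\end{equation}
It enters only through the prime number estimate \eqref{eq:pnt} below.

\begin{remark}
We prove nothing about \eqref{eq:KS} or \eqref{eq:FGH} for $\zeta$ itself. Our functions come from a fixed point argument, and we do not claim that they satisfy the Riemann hypothesis. Their degree need not be an integer, contrary to the degree conjecture for the Selberg class. The factor $g(k)$ in Theorem~\ref{thm:KS} is prescribed rather than explained. That theorem shows that the two conjectures are compatible with an exact Euler product and functional equation, and also that these axioms do not determine the moment constants.
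\end{remark}

The construction plays two corrections against each other. A function analytic in $\mre s>1/2$ can be made to satisfy \eqref{eq:FE} at the cost of an error which \emph{decays} in a slightly smaller half-plane. A decaying function can be absorbed into an Euler product at the cost of an error which is analytic in a \emph{larger} half-plane. By \eqref{eq:QRH} the second error grows very slowly. This makes the composition of the two steps a contraction, and it lets us control the fixed point on the critical line. The idea of imitating a Mellin transform by a sum over primes with unimodular coefficients comes from work of Seip \cite{Seip}, Bochkov and Romanov \cite{BR} and Andersson \cite{Andersson}, who prescribe the zeros and poles of $L(s,f)$ without a functional equation.

We have not optimized the degree. Some restriction is necessary, since the only functions in the Selberg class with $0<d<2$ are $\zeta$ and the shifted Dirichlet $L$-functions \cite{KP1,KP7}.

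\begin{problem}
Find the infimum of the degrees $d$ for which the conclusions of Theorem~\ref{thm:main} hold with $A=d/2$.
\end{problem}

\subsection*{Organization} Section~\ref{sec:prelim} collects estimates for sums over primes. The $L$-functions are built in Section~\ref{sec:construction}. Theorem~\ref{thm:main} is proved in Section~\ref{sec:main} and Theorem~\ref{thm:KS} in Section~\ref{sec:KS}.

\section{Preliminary estimates}\label{sec:prelim}
We write $s=\sigma+it$ and $\tau=|t|+3$, and we set
\[L_y(s,z)=\prod_{p\le y}(1-z(p)p^{-s})^{-1}.\]
Implied constants may depend on $A$ and $d$, and in almost sure statements also on $z$.

\begin{lemma}\label{lem:primes}
Uniformly for $x\ge1$ and real $t$,
\begin{equation}\label{eq:pnt}
\sum_{p\le x}p^{-it}\log p=\int_1^xu^{-it}\,du+O(x^{0.92}\log\tau).
\end{equation}
For almost every $z$ we have, in the same range,
\begin{equation}\label{eq:random}
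\sum_{p\le x}z(p)^jp^{-it}\log p\ll\sqrt x\log(2x)\sqrt{\log\tau},\qquad j=1,2.
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{eq:QRH} and \cite[Thm.~9.6(A)]{Titchmarsh}, the continuation of $\sum_pp^{-s}\log p$ equals $1/(s-1)+O(\log\tau)$ for $\sigma\ge0.9$. Apply Perron's formula with a height $H\in[x,x+3]$ such that $\big||t|-H\big|\ge1$, and move the contour to the line $0.9$. The residue $x^{1-it}/(1-it)$ occurs if $|t|<H$, and this expression is $O(1)$ otherwise. The other terms are $O(x^{0.9}\log(2x)\log(x\tau))$, which gives \eqref{eq:pnt}.

Let $x,H\ge3$ be integers and take a grid of mesh $x^{-2}$ in $[-H,H]$. By Hoeffding's inequality, if $C$ is large, the sum in \eqref{eq:random} exceeds $C\sqrt{x\log x\log(xH)}$ somewhere on the grid with probability at most $(xH)^{-2}$. Its derivative in $t$ is $O(x\log x)$, so \eqref{eq:random} follows from the Borel--Cantelli lemma.
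\end{proof}

From now on $z$ satisfies \eqref{eq:random}. Partial summation shows that $\log L(s,z)$ is analytic for $\sigma>1/2$, and that for $0<\delta\le1$ and $\sigma\ge1/2+\delta$,
\begin{equation}\label{eq:crude}
\log L(s,z)\ll\delta^{-1}\sqrt{\log\tau},\qquad\frac{L'}{L}(s,z)\ll\delta^{-2}\sqrt{\log\tau}.
\end{equation}
We need sharper information at distance about $(\log T)^{-1/2}$ from the critical line. This is the scale of the Granville--Soundararajan prime model in \cite[Sec.~2.2]{FGH}. Write $V=V(T)$ and
\[\alpha_1=\frac12+\frac1{\sqrt{\log T}},\qquad\alpha_2=\frac12+\frac V{\log T}.\]

\begin{lemma}\label{lem:large}
For almost every $z$, the following hold as $T\to\infty$ through powers of $2$.
\begin{enumerate}
\item[(i)] If $\sigma\ge\alpha_1$ and $|t|\le3T$, then $\big|\log|L(s,z)|\big|\le(1+o(1))V$.
\item[(ii)] If $\kappa>0$ is fixed and $k=\kappa(\log T)/V$, then
\[\frac1T\int_{-3T}^{3T}|L(\alpha_1+it,z)|^{2k}\,dt\le T^{\kappa^2+o(1)}.\]
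\item[(iii)] If $0<\lambda<1$ is fixed, then $\log|L(\alpha_2+it,z)|\ge(\lambda-o(1))V$ for at least $T^{1-\lambda^2-o(1)}$ integers $t\in[T,2T]$.
\end{enumerate}
\end{lemma}
\begin{proof}
By monotonicity it is enough to consider rational $\kappa$ and $\lambda$. Put $W(s)=\mre\sum_pz(p)p^{-s}$ and $v(\sigma)=\sum_pp^{-2\sigma}$. Then $\log|L(s,z)|=W(s)+O(\log\log T)$ for $\sigma\ge\alpha_1$, and
\[v(\alpha_1)\sim v(\alpha_2)\sim\tfrac12\log\log T=V^2/\log T.\]
The function $\log\EE e^{x\mre z(p)}$ lies between $0$ and $x^2/4$, and it is asymptotic to $x^2/4$ as $x\to0$. Hence
\[\EE e^{xW(s)}\le e^{x^2v(\sigma)/4},\qquad\PP(|W(s)|>u)\le2e^{-u^2/v(\sigma)}.\]
For (i), apply the second bound on a grid of mesh $(\log T)^{-2}$ in the rectangle $\alpha_1\le\sigma\le2$, $|t|\le3T$, and use \eqref{eq:crude} and Borel--Cantelli. For (ii), apply the first bound with $x=2k$, Markov's inequality and Borel--Cantelli.

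For (iii) we use the second moment method, strengthened in the usual way by concentration. Write $W_t=W(\alpha_2+it)$ and $v=v(\alpha_2)$. The primes $p\le\log T$ contribute $o(v)$ to $v$, so for each fixed real $\kappa$,
\[\log\EE\exp\big(\kappa(\log T)W_t/V\big)=(\kappa^2/4+o(1))\log T.\]
The G\"artner--Ellis theorem \cite[Sec.~2.3]{DZ} gives $\PP(W_t>\lambda V)=T^{-\lambda^2+o(1)}$. If $1\le|t-t'|\le T$, then
\[\sum_pp^{-2\alpha_2-i(t-t')}\ll\log\log\log T,\]
by the trivial bound for $p\le(\log T)^{20}$ and by \eqref{eq:pnt} for the other primes. The coefficients of $W_t+W_{t'}$ therefore have square sum $(2+o(1))v$, and
\[\PP(W_t+W_{t'}>2\lambda V)\le T^{-2\lambda^2+o(1)}.\]
Let $W^{\max}$ be the maximum of $W_t$ over a run of $\lfloor T^{\lambda^2}\rfloor$ consecutive integers. The number of $t$ in the run with $W_t>\lambda V$ has first and second moments $T^{o(1)}$, so $\PP(W^{\max}>\lambda V)\ge T^{-o(1)}$. Changing $z(p)$ changes $W^{\max}$ by at most $2p^{-\alpha_2}$. The bounded differences inequality \cite{McDiarmid} gives
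\[\PP\big(|W^{\max}-\EE W^{\max}|>\varepsilon V\big)\le2e^{-\varepsilon^2V^2/(2v)}\le T^{-\varepsilon^2/3}\]
for fixed $\varepsilon>0$ and large $T$. It follows first that $\EE W^{\max}\ge(\lambda-\varepsilon)V$, and then that $W^{\max}<(\lambda-2\varepsilon)V$ with probability at most $T^{-\varepsilon^2/3}$. Divide $[T,2T]$ into runs. The probability that this happens for more than half of them is at most $2T^{-\varepsilon^2/3}$, which is summable over $T$.
\end{proof}

The next lemma absorbs a decaying function into the Euler product. Let $\mathcal B$ be the complete metric space of functions $h$ which are continuous for $\sigma\ge0.51$, analytic in the interior, and satisfy
\[\|h\|=\sup_{\sigma\ge0.51}|s|^2|h(s)|\le1.\]
For $h\in\mathcal B$ define $f_h\in\TT^\infty$ by
\[f_h(p)=z(p)\exp\big(\mu_p\overline{z(p)}-\overline{\mu_p}z(p)\big),\qquad\mu_p=\frac{\log p}{2\pi}\int_{\mathbb R}h(0.51+iv)p^{-0.49+iv}\,dv.\]
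The exponent is purely imaginary, and
\begin{equation}\label{eq:mu}
|f_h(p)-z(p)|\le2|\mu_p|\le2\|h\|p^{-0.49}\log p.
\end{equation}

\begin{lemma}\label{lem:absorb}
The function $E_h(s)=\log L(s,f_h)-\log L(s,z)-h(s)$ continues analytically from $\sigma>1$ to a neighbourhood of $\sigma\ge0.49$. In this half-plane, uniformly for $h,h'\in\mathcal B$ and $y\ge2$,
\begin{gather}
E_h(s)\ll(\log\tau)^{1/4},\qquad E_h(s)-E_{h'}(s)\ll\|h-h'\|(\log\tau)^{1/4},\label{eq:Ebound}\\
E_h(s)=\log\frac{L_y(s,f_h)}{L_y(s,z)}+O\big(y^{-0.06}\log\tau+y^{0.02}\tau^{-1}\big).\label{eq:Eshort}
\end{gather}
\end{lemma}
\begin{proof}
Put $\Theta_1(s)=\sum_pp^{-s}\log p-1/(s-1)$ and $\Theta_2(s)=\sum_pz(p)^2p^{-s}\log p$. By Lemma~\ref{lem:primes} and partial summation, both are analytic for $\sigma>0.92$, and for $\sigma\ge0.98$,
\begin{equation}\label{eq:Theta}
\begin{split}
\Theta_1(s)&=\sum_{p\le y}\frac{\log p}{p^s}-\int_1^yx^{-s}\,dx+O(y^{-0.06}\log\tau),\\
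\Theta_2(s)&=\sum_{p\le y}\frac{z(p)^2\log p}{p^s}+O(y^{-0.06}\log\tau).
\end{split}
\end{equation}
The choice $y=(\log\tau)^{25/2}$ shows that both are $O((\log\tau)^{1/4})$ there.

Since $f_h(p)=z(p)+\mu_p-\overline{\mu_p}z(p)^2+O(|\mu_p|^2)$, we consider
\[e_p(s)=\log\frac{1-z(p)p^{-s}}{1-f_h(p)p^{-s}}-\frac{\mu_p-\overline{\mu_p}z(p)^2}{p^s}.\]
As a function of $\mu_p$, this vanishes at $0$ and has gradient $O(|\mu_p|p^{-\sigma}+p^{-2\sigma})$. Thus, for $\sigma\ge0.49$, both $e_p(s)$ and its Lipschitz constant with respect to $h$ are $O(p^{-1.4})$. For $\sigma>1$, Cauchy's formula gives
\[\frac1{2\pi}\int_{\mathbb R}\frac{h(0.51+iv)}{s-0.51-iv}\,dv=h(s).\]
Inserting the definition of $\mu_p$, we therefore find that
\begin{multline*}
E_h(s)=\sum_pe_p(s)+\frac1{2\pi}\int_{\mathbb R}h(0.51+iv)\Theta_1(s+0.49-iv)\,dv\\
-\frac1{2\pi}\int_{\mathbb R}\overline{h(0.51+iv)}\,\Theta_2(s+0.49+iv)\,dv.
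\end{multline*}
This formula provides the continuation and \eqref{eq:Ebound}. To obtain \eqref{eq:Eshort}, insert \eqref{eq:Theta} and collect the terms with $p\le y$. The integral over $[1,y]$ contributes
\[\ll\int_{\mathbb R}\frac{y^{0.02}\,dv}{(1+v^2)(1+|t-v|)}\ll y^{0.02}\tau^{-1}.\qedhere\]
\end{proof}

\section{Construction of the $L$-functions}\label{sec:construction}
Write $F^*(s)=\overline{F(1-\overline s)}$. For $Q\ge1$ put
\[\Gamma_Q(s)=Q^s\Gamma(ds/2),\quad X(s)=\frac{\Gamma_Q(1-s)}{\Gamma_Q(s)},\quad Y(s)=Q\big(1-(s-\tfrac12)^2\big)^{A/2}.\]
In the strip $0<\sigma<1$, the functions $X$ and $Y$ have analytic logarithms which are real on the real axis. For $0.2\le\sigma\le0.8$ we have
\[|X(s)|\asymp(Q\tau^{d/2})^{1-2\sigma},\qquad|Y(s)|\asymp Q\tau^A,\qquad\arg Y(s)\ll1.\]
In this section, implied constants do not depend on $Q$ unless indicated.

Let $G$ be analytic for $\sigma>1/2$ and bounded by a power of $\tau$ in each smaller half-plane. Its smoothed partial sum of length $Y$ is
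\[D(s)=\frac1{2\pi i}\int_{(2)}G(s+u)Y(s)^ue^{u^2}\,\frac{du}u,\qquad0<\sigma<1.\]
Suppose that $0.2\le\sigma\le0.8$ and $1/2<\alpha\le1$, with $\alpha\ne\sigma$. Moving the contour to $\mre(s+u)=\alpha$ gives
\begin{equation}\label{eq:shift}
D(s)=\mathbf 1_{\sigma>\alpha}G(s)+O\left(\frac{(Q\tau^A)^{\alpha-\sigma}}{|\alpha-\sigma|}\int_{\mathbb R}|G(\alpha+it+iv)|e^{-v^2/2}\,dv\right).
\end{equation}
Let $U=U^*$ be analytic for $0<\sigma<1$, and set
\begin{equation}\label{eq:F1}
F_1=D+XD^*+X^{1/2}U.
\end{equation}
Then $\Gamma_QF_1=(\Gamma_QF_1)^*$. For Theorem~\ref{thm:main} we take $U=0$. We now glue $F_1$ to $G$ by means of a Cauchy integral.

\begin{lemma}\label{lem:glue}
Suppose that $|G(s)|\le K\tau$ for $\sigma\ge0.505$ and that $|U(s)|\le K\tau$. There is an entire function $F$, depending real-linearly on the pair $(G,U)$, such that $\Gamma_QF$ is entire, $\Gamma_QF=(\Gamma_QF)^*$, and
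\begin{align}
F(s)-G(s)&\ll KQ^{-0.005}|s|^{-3},&&\sigma\ge0.51,\label{eq:FG}\\
F(s)-F_1(s)&\ll KQ^{0.005}\tau^{-3},&&1/2\le\sigma\le0.7.\label{eq:FF1}
\end{align}
\end{lemma}
\begin{proof}
We may assume that $K=1$. Apply \eqref{eq:shift} with $\alpha=0.505$ at $s$ and at $1-\overline s$. Since $d/2\ge A$, we get
\begin{equation}\label{eq:F1G}
F_1(s)-G(s)\ll\tau(Q\tau^A)^{0.505-\sigma},\qquad0.51\le\sigma\le0.8.
\end{equation}

We need an entire function of about the size of $\Gamma(ds/2)$. Let $\xi$ be Riemann's $\xi$-function and put
\[\Xi(s)=(s-\tfrac12)^m\,\xi\big(\tfrac12+d(s-\tfrac12)\big),\qquad m=\lfloor(d-1)/4\rfloor-6.\]
Then $|\Xi^*|=|\Xi|$. The gamma factor in $\Xi$ is $\Gamma(ds/2-(d-1)/4)$, whose modulus for $\sigma\ge1/2$ is $\asymp|s|^{-(d-1)/4}|\Gamma(ds/2)|$. Since $(u-1)\zeta(u)\ll|u|^2$ for $\mre u\ge1/2$ and $|\zeta(u)|\gg1$ for $\mre u\ge2$, we obtain
\begin{align*}
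|\Xi(s)|&\ll|s|^{-3}|\Gamma(ds/2)|,&&\sigma\ge1/2,\\
|\Xi(s)|&\gg|s|^{-5}|\Gamma(ds/2)|,&&0.7\le\sigma\le0.8.
\end{align*}

Let $J=\Gamma_Q(G-F_1)$. By \eqref{eq:F1G}, the quotient $J/\Xi$ is analytic and $O(Q^{0.505}\tau^{-2})$ for $0.7\le\sigma\le0.8$. For $\sigma\ne3/4$ define
\[C(s)=\frac{\Xi(s)}{2\pi i}\int_{(3/4)}\frac{J(u)}{\Xi(u)}\,\frac{du}{u-s}.\]
Moving the contour away from $s$, to the line $0.7$ or $0.8$, shows that $C(s)\ll Q^{0.505}|\Xi(s)|$. Hence
\begin{equation}\label{eq:C}
\frac{C(s)+C^*(s)}{\Gamma_Q(s)}\ll Q^{0.505-\sigma}|s|^{-3},\qquad\sigma\ge1/2.
\end{equation}
By the residue theorem, the continuation of $C$ from the left across the line $\sigma=3/4$ is $C+J$. Therefore
\[\Lambda=C+C^*+\begin{cases}\Gamma_QG,&\sigma>3/4,\\ \Gamma_QF_1,&1/4<\sigma<3/4,\\ (\Gamma_QG)^*,&\sigma<1/4,\end{cases}\]
extends across $\sigma=3/4$. It satisfies $\Lambda=\Lambda^*$, so it also extends across $\sigma=1/4$ and is entire. Put $F=\Lambda/\Gamma_Q$. The estimates follow from \eqref{eq:F1G} and \eqref{eq:C}, because $0.005A\ge4$.
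\end{proof}

\begin{theorem}\label{thm:construction}
Suppose that $z$ satisfies \eqref{eq:random} and that $U(s)\ll\exp(\sqrt{\log\tau})$. For every sufficiently large $Q$ there is an $h\in\mathcal B$ such that $f=f_h$ has the following properties. We have $|f(p)-z(p)|\le p^{-0.48}$, and $L(s,f)$ is an $L$-function of degree $d$ with this $Q$. It has no zeros for $\sigma\ge0.51$, it is bounded by a power of $\tau$ for $\sigma\ge1/2$, and
\begin{equation}\label{eq:AFE}
L(s,f)=F_1(s)+O_Q(\tau^{-3}),\qquad1/2\le\sigma\le0.7,
\end{equation}
where $F_1$ is formed from $U$ and $G(s)=L(s,z)e^{E_h(s)}$.
\end{theorem}
\begin{proof}
For $h\in\mathcal B$ let $G_h(s)=L(s,z)e^{E_h(s)}$, and let $F_h$ be the function that Lemma~\ref{lem:glue} attaches to $(G_h,U)$. By \eqref{eq:crude} and \eqref{eq:Ebound},
\[G_h^{\pm1}\ll\tau^{1/2},\qquad G_h^{\pm1}-G_{h'}^{\pm1}\ll\|h-h'\|\tau^{1/2}\]
for $\sigma\ge0.505$, uniformly in $h$ and $h'$. Apply \eqref{eq:FG} to $(G_h,U)$ and to $(G_h-G_{h'},0)$. This gives
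\[\left\|\frac{F_h-G_h}{G_h}\right\|\ll Q^{-0.005},\qquad\left\|\frac{F_h-G_h}{G_h}-\frac{F_{h'}-G_{h'}}{G_{h'}}\right\|\ll Q^{-0.005}\|h-h'\|.\]
For large $Q$, the map $h\mapsto\log(F_h/G_h)$ is therefore a contraction of $\mathcal B$. Its fixed point satisfies $\|h\|\ll Q^{-0.005}$ and $F_h=G_he^h$ for $\sigma\ge0.51$. By the definition of $E_h$, this says that $F_h(s)=L(s,f_h)$ for $\sigma>1$.

The bound for $f(p)-z(p)$ follows from \eqref{eq:mu}. Lemma~\ref{lem:glue} gives \eqref{eq:FE} and \eqref{eq:AFE}, and together with \eqref{eq:shift} it gives the polynomial bound for $\sigma\ge1/2$. That bound and \eqref{eq:FE} show that $\Lambda$ has finite order.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}
Let $L(s)=L(s,f)$, $G$ and $E=E_h$ be given by Theorem~\ref{thm:construction}, with $Q$ an integer. We allow any $U$ as in that theorem, since this is needed in Section~\ref{sec:KS}. Implied constants may now depend on $Q$ and $U$, and $T$ is a power of $2$ unless we say otherwise. Note that $f$ depends on all of $z$. All our probabilistic statements will therefore concern $z$ alone, and will be uniform in the possible values of $f$.

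\subsection{Proof of parts (b) and (c)}
Let $|t|\le5T/2$, and let $G^\sharp(t)$ be the integral in \eqref{eq:shift} with $\alpha=\alpha_1$. By \eqref{eq:crude}, \eqref{eq:Ebound} and Lemma~\ref{lem:large}(i),
\begin{equation}\label{eq:Gsharp}
G^\sharp(t)\ll1+e^{o(V)}\int_{-T/2}^{T/2}|L(\alpha_1+it+iv,z)|e^{-v^2/2}\,dv\le e^{(1+o(1))V}.
\end{equation}
We have $T^{A(\alpha_1-1/2)}=e^{o(V)}$. Hence \eqref{eq:AFE} and \eqref{eq:shift} give
\begin{equation}\label{eq:near}
L(s)=\mathbf 1_{\sigma>\alpha_1}G(s)+O\big(e^{o(V)}\tau^{A(1/2-\sigma)}(1+G^\sharp(t))+\tau^{-3}\big)
\end{equation}
whenever $1/2\le\sigma\le0.7$ and $|\sigma-\alpha_1|\ge1/\log T$.

We begin with the upper bounds. By \eqref{eq:near} and the functional equation, $|L(s)|\le e^{(1+o(1))V}$ for $|\sigma-1/2|\le1/\log T$. This is the upper bound in \eqref{eq:FGH}. Cauchy's estimate also gives $L'(1/2+it)\ll T^{o(1)}$ for $|t|\le9T/4$. Now let $k=\kappa(\log T)/V$. From \eqref{eq:near}, the first inequality in \eqref{eq:Gsharp}, Minkowski's inequality and Lemma~\ref{lem:large}(ii), we get $M_k(T;L)\le T^{\kappa^2+o(1)}$. For $\kappa>1$ we combine the case $\kappa=1$ with the bound for the maximum, and obtain $M_k(T;L)\le T^{2\kappa-1+o(1)}$.

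Next let $T\le|t|\le2T$ and $\alpha_2\le\sigma\le0.7$. The error term in \eqref{eq:near} is $O(e^{-(A-2)V})$, while $|G(s)|\ge e^{-2V}$ by Lemma~\ref{lem:large}(i). Thus
\begin{equation}\label{eq:LG}
L(s)=(1+o(1))G(s)\ne0.
\end{equation}
There are no zeros with $\sigma\ge0.51$, and the non-real zeros are symmetric about the critical line. This proves (c).

For the lower bounds, fix $0<\lambda<1$ and let $t_0$ be one of the integers in Lemma~\ref{lem:large}(iii). By \eqref{eq:LG} we have $|L(\alpha_2+it_0)|\ge e^{(\lambda-o(1))V}$. Apply the maximum principle to $L(s)e^{(s-it_0)^2}$ in the strip $1/2\le\sigma\le2$. Since $L$ has polynomial growth and is bounded on the line $\sigma=2$, there is a $t_1$ with $|t_1-t_0|\le\log T$ and
\[|L(1/2+it_1)|\ge e^{(\lambda-o(1))V}.\]
By the bound for $L'$, such an inequality persists on an interval of length $T^{-o(1)}$. It therefore holds on a subset of $[0,3T]$ of measure at least $T^{1-\lambda^2-o(1)}$, and
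\[M_k(3T;L)\ge T^{2\kappa\lambda-\lambda^2-o(1)}.\]
Letting $\lambda\to1$ proves \eqref{eq:FGH}, and letting $\lambda\to\min(\kappa,1)$ gives the lower bounds for the moments. Multiplying $T$ by a bounded factor changes $V$ and $k$ by factors $1+o(1)$. By H\"older's inequality, (b) therefore holds as $T\to\infty$ through all real values. \qed

\subsection{Proof of part (a)}
In this subsection $k$ lies in a fixed compact subset of $(0,\infty)$, on which implied constants may depend. Put
\[\cL=\log T,\quad N=T^A,\quad y_0=(\log\cL)^{10},\quad y=e^{(\log\cL)^2},\quad\eta=1/\log y.\]
For a function of $t$, let $\|\cdot\|_q$ denote its $L^q$ mean over $[T,2T]$. The letter $I$ denotes an interval $[T,\theta T]$, where $\theta\in(1,2]$ is a fixed rational number.

The characters of $\TT^\infty$ are the maps $w\mapsto w(r)$, for positive rationals $r$. The flow $w^t(n)=w(n)n^{-it}$ preserves the Haar measure. By Parseval's identity, every $\Phi\in L^2(\TT^\infty)$ satisfies
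\begin{equation}\label{eq:variance}
\EE\left|\frac1{|I|}\int_I\Phi(w^t)\,dt-\EE\Phi\right|^2\ll\sum_{r\ne1}|\widehat\Phi(r)|^2\min\big(1,(T\log r)^{-2}\big).
\end{equation}
Let $\sum'$ denote a sum over integers with no prime factor $p\le y$, and put
\[P(w)=L_y(1/2,w),\quad R(w)=\sideset{}{'}\sum_{n\le N}\frac{w(n)}{\sqrt n},\quad B(x,w)=\frac1{\sqrt x}\sideset{}{'}\sum_{n\le x}w(n).\]
Independence of the Euler factors gives, for fixed $q>0$,
\begin{equation}\label{eq:euler}
\EE|L_y(s,w)|^q\ll(\log y)^{O(1)},\qquad\sigma\ge1/2-\eta.
\end{equation}

Our first aim is to separate the small primes from the large ones. The resulting errors are measured by
\[\Delta(w)=\int_1^\infty|B(x,w)|\,d\rho(x),\qquad d\rho=\frac12\delta_N+\frac\eta4\min\left(\frac xN,\frac Nx\right)^\eta\frac{dx}x.\]
The measure $\rho$ has mass at most $1$. Let $e(k)$ be the function which is linear between consecutive integers, with $e(0)=0$ and $e(m)=m^2-1$ for $m\ge1$. Note that $e(k)<k^2$ for all $k>0$.

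\begin{lemma}\label{lem:Delta}
We have $\EE\Delta^{2k}\ll\cL^{e(k)}$, and this remains true if $\sum'$ is replaced by $\sum$. For almost every $z$, we have $\|\Delta(z^t)\|_{2k}^{2k}\ll\cL^{e(k)}$ for all $k>0$.
\end{lemma}
\begin{proof}
By H\"older's inequality we may assume that $k=m$ is an integer. It is proved in \cite{HNR,HL} that
\[\EE\Big|\sum_{n\le x}w(n)\Big|^{2m}\ll x^m(\log2x)^{(m-1)^2}.\]
The left-hand side counts solutions of an equation, so it can only decrease when the sum is restricted. Hence $\EE\Delta^{2m}\ll\cL^{(m-1)^2}$, which proves the first claim. For $m\ge2$, the probability that $\|\Delta(z^t)\|_{2m}^{2m}>\cL^{m^2-1}$ is then $O(\cL^{-2})$, which is summable over $T$.

For $m=1$, observe that the Fourier coefficient of $|B(x,\cdot)|^2$ at a reduced fraction $a/b$ is at most $1/\max(a,b)$, and vanishes unless $a,b\le x$. By \eqref{eq:variance}, the variance of $\|B(x,w^t)\|_2^2$ is
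\[\ll\sum_{a\le x}\frac1{a^2}\sum_{j\ge1}\min\Big(1,\frac a{jT}\Big)^2\ll\frac{\log2x}T.\]
Its mean is at most $1$. Integrating against $\rho$, we see that $\|\Delta(z^t)\|_2^2>2$ with probability $O(\cL/T)$.
\end{proof}

\begin{lemma}\label{lem:split}
Let $H$ be analytic and of polynomial growth for $\mre u\ge-\eta$, and let $Y\asymp N$ be positive. Then
\[\frac1{2\pi i}\int_{(2)}H(u)\sideset{}{'}\sum_n\frac{w(n)}{n^{1/2+u}}\,Y^ue^{u^2}\,\frac{du}u=H(0)R(w)+O\big(\eta^{-2}H^\sharp\Delta(w)\big),\]
where $H^\sharp=\sum_\pm\int_{\mathbb R}|H(\pm\eta+iv)|e^{-v^2}\,dv$. The same holds with $\sum'$ replaced by $\sum$ throughout.
\end{lemma}
\begin{proof}
The difference between the integral and $H(0)R(w)$ is $\sum'w(n)n^{-1/2}K(n)$, where
\[K(x)=\frac1{2\pi i}\int_{(2)}H(u)(Y/x)^ue^{u^2}\,\frac{du}u-H(0)\mathbf 1_{x\le N}.\]
Move the contour to $\mre u=-\eta$ if $x\le N$ and to $\mre u=\eta$ if $x>N$. On each side of $N$ this gives
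\[|K(x)|+|xK'(x)|\ll\eta^{-1}H^\sharp\min(x/N,N/x)^\eta.\]
Now sum by parts. There is no contribution from infinity, since the original contour shows that $K(x)$ decays like $x^{-2}$.
\end{proof}

Apply Lemma~\ref{lem:split} with $Y=N$ and $H(u)=L_y(1/2+u,w)$. The same integral arises from the unrestricted version with $H=1$, in which we may replace $N$ by any $N'\asymp N$. By Lemma~\ref{lem:Delta}, \eqref{eq:euler} and H\"older's inequality with an exponent close to $1$ on $\Delta$, the error terms have $2k$th moment $o(\cL^{k^2})$. In view of \eqref{eq:order}, we conclude that
\begin{equation}\label{eq:factor}
\EE|P|^{2k}\,\EE|R|^{2k}=\EE|PR|^{2k}\sim\cM_k(N')\qquad\text{uniformly for }N'\asymp N.
\end{equation}
In particular, $\cM_k$ is slowly varying and $\EE|R|^{2k}\to\infty$.

The polynomial $R$ is much longer than $T$, and $k$ need not be an integer. To use \eqref{eq:variance}, we show that the frequencies of a power of $|R|$ cannot concentrate. The reason is that $R$ hardly changes when nearby primes are permuted.

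\begin{lemma}\label{lem:spread}
Let $\Psi=(1+|R|^2)^k$. For every real number $\omega$,
\[\sum_{\substack{r\ne1\\|\log r-\omega|\le T^{-1/2}}}|\widehat\Psi(r)|^2\ll\cL^{O(1)}y^{-1/40}.\]
\end{lemma}
\begin{proof}
Let $\beta=y^{-1/20}$, and cover $(y,N]$ by consecutive blocks $(x,x+\beta x]$, starting from $x=y$. By \eqref{eq:pnt}, each block contains $\gg\beta x/\cL$ primes. Let $\pi$ be a uniformly random permutation of these primes which preserves each block. Extend it multiplicatively, and let $\Psi_\pi$ and $R_\pi$ be obtained by replacing each $w(p)$ by $w(\pi(p))$.

For $n$ occurring in $R$ we have $\pi(n)/n=1+O(\beta\cL)$, so $\EE|R_\pi-R|^2\ll\beta\cL$. All moments of $R$ and of its partial sums are $\cL^{O(1)}$. Since $|\Psi_\pi-\Psi|\ll|R_\pi-R|(1+|R|+|R_\pi|)^{2k}$, the Cauchy--Schwarz inequality gives
\[\EE|\Psi_\pi-\Psi|^2\ll\cL^{O(1)}\beta^{1/2}.\]
We may therefore replace $\Psi$ by $\Psi_\pi$ and average over $\pi$. It remains to bound
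\begin{equation}\label{eq:perm}
\sum_{r\ne1}|\widehat\Psi(r)|^2\,\PP_\pi\big(|\log\pi(r)-\omega|\le T^{-1/2}\big).
\end{equation}

Let $\partial_p$ denote differentiation with respect to $\arg w(p)$. Then
\[\partial_pR=i\sum_{m\ge1}\frac{w(p)^m}{p^{m/2}}\sideset{}{'}\sum_{n\le N/p^m}\frac{w(n)}{\sqrt n}\]
for $y<p\le N$, and hence $\sum_p\EE|\partial_p\Psi|^2\ll\cL^{O(1)}$. By Parseval's identity, the $r$ which involve more than $\sqrt y$ primes contribute $O(\cL^{O(1)}y^{-1/2})$ to \eqref{eq:perm}.

For any other $r\ne1$, choose a prime $p$ occurring in $r$, say in the block at $x$, and condition on the images of the other primes in $r$. Then $\pi(p)$ is uniformly distributed over $\gg\beta x/\cL$ primes. At most $O(1+xT^{-1/2})$ of them satisfy the condition in \eqref{eq:perm}. The probability is thus $O(y^{-1/2})$, and the lemma follows.
\end{proof}

Let $\vartheta(t)=\arg\Gamma_Q(1/2+it)$, with $\vartheta(0)=0$. Let $\mathcal C$ be the set of $c\in\TT^\infty$ with $|c(p)-1|\le p^{-0.48}$ for $p\le y_0$ and $c(p)=1$ for $p>y_0$. Put
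\[D_c(t)=P(cz^t)R(z^t).\]
For real $k$ we write $\binom{2k}{k}=\Gamma(2k+1)/\Gamma(k+1)^2$.

\begin{lemma}\label{lem:ergodic}
For almost every $z$, the following hold for all $k>0$, all $\theta$ and all positive integers $Q$, uniformly in $c\in\mathcal C$:
\[\frac1{|I|}\int_I|D_c|^{2k}\,dt\sim\cM_k(N),\qquad\frac1{|I|}\int_I|2\mre(e^{i\vartheta}D_c)|^{2k}\,dt\sim\binom{2k}{k}\cM_k(N).\]
\end{lemma}
\begin{proof}
By \eqref{eq:factor} we may replace $\cM_k(N)$ by $\EE|PR|^{2k}$. The logarithm of this quantity is convex in $k$ and is $O(\log\cL)$ on compact sets, so it changes by $o(1)$ when $k$ changes by $1/\cL$. Since $L^{2k}$ means increase with $k$, it suffices to prove the formulas uniformly for the $O(\cL)$ multiples of $1/\cL$ in a compact range of $k$. Call a random variable \emph{negligible} if its expected modulus is $O_m(\cL^{-m})$ for every $m$. Almost surely, such a variable is $o(1)$ for all these $k$ at once.

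For a fixed integer $j$ put $\phi_j(u)=|u|^{2k}(u/|u|)^{2j}$. For a reduced fraction put $\hgt(a/b)=ab$. We have
\[\log\frac{P(cw)}{P(w)}=\sum_{p\le y_0}\sum_{m\ge1}\frac{c(p)^m-1}{mp^{m/2}}w(p)^m,\]
and $|c(p)^m-1|/m\le p^{-0.48}$. Exponentiating, we see that the Fourier coefficients of $\phi_j(P(cw)/P(w))$ are bounded in modulus by numbers $b(r)$ which do not depend on $c$, involve only primes $p\le y_0$, and satisfy
\begin{equation}\label{eq:wiener}
\sum_rb(r)\hgt(r)^\eta\le\exp\Big(O\Big(\sum_{p\le y_0}p^{-0.97}\Big)\Big)\ll\cL.
\end{equation}
To obtain an estimate which is uniform in $c$, we may therefore replace $\phi_j(P(cw))$ by $w(r)\phi_j(P(w))$ and sum over $r$ with the weights $b(r)$. We do this three times.

\textbf{I.} Let $j\ne0$. Since $\vartheta''\asymp1/T$ on $I$, the second derivative test gives $\int_Ie^{2ij\vartheta(t)-i\omega t}\,dt\ll\sqrt T$ for all real $\omega$. By Parseval's identity,
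\[\EE\left|\frac1{|I|}\int_Ie^{2ij\vartheta(t)}\Phi(w^t)\,dt\right|^2\ll\frac{\EE|\Phi|^2}T.\]
Taking $\Phi=w(r)\phi_j(PR)$, we find that the supremum over $c$ of the modulus of the mean of $e^{2ij\vartheta}\phi_j(D_c)$ over $I$ is negligible.

\textbf{II.} Apply \eqref{eq:variance} to $\Phi=w(r)|P|^{2k}$. Multiplying out the Euler product gives
\[\sum_{r'}\big|\widehat{|P|^{2k}}(r')\big|^2\hgt(r')^\eta\ll(\log y)^{O(1)}.\]
If $\hgt(r)$ and $\hgt(r')$ are at most $T^{1/4}$, then either $rr'=1$ or $|\log(rr')|\ge T^{-1/2}$. So the variance is $O(\cL T^{-\eta/4})$ when $\hgt(r)\le T^{1/4}$. By \eqref{eq:wiener}, the other $r$ have total weight $O(\cL T^{-\eta/4})$. Since $\EE|P(cw)|^{2k}=\EE|P|^{2k}$, it follows that
\[\sup_{c\in\mathcal C}\left|\frac1{|I|}\int_I|P(cz^t)|^{2k}\,dt-\EE|P|^{2k}\right|\]
is negligible.

\textbf{III.} Apply \eqref{eq:variance} to $\Phi=w(r)|P|^{2k}(\Psi-\EE\Psi)$. The last factor depends only on primes $p>y$, and the others only on primes $p\le y$. By Lemma~\ref{lem:spread}, the variance is $O(\cL^{O(1)}y^{-1/40})$, uniformly in $r$. Together with \textbf{II}, this shows that
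\[\sup_{c\in\mathcal C}\left|\frac1{|I|}\int_I|P(cz^t)|^{2k}\Psi(z^t)\,dt-\EE|P|^{2k}\,\EE\Psi\right|\]
is negligible.

For every $\varepsilon>0$ we have $|R|^{2k}\le\Psi\le(1+\varepsilon)|R|^{2k}+O_\varepsilon(1)$. Since $\EE|R|^{2k}\to\infty$, steps \textbf{II} and \textbf{III} prove the first formula. For the second, approximate $|2\cos x|^{2k}$ uniformly by its Fej\'er means, with $x=\vartheta+\arg D_c$. The constant term is $\binom{2k}{k}$, and the other terms are covered by \textbf{I}.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:main}]
On the critical line, $X^{1/2}=e^{-i\vartheta}$ and $D^*=\overline D$. So \eqref{eq:AFE} reads
\begin{equation}\label{eq:Z}
e^{i\vartheta(t)}L(1/2+it)=Z(t)+U(1/2+it),
\end{equation}
where $Z$ is real and $Z(t)=2\mre\big(e^{i\vartheta(t)}D(1/2+it)\big)+O(\tau^{-3})$. For $T\le t\le2T$, apply Lemma~\ref{lem:split} with $w=z^t$, $Y=Y(1/2+it)$ and
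\[H_t(u)=L_y(1/2+it+u,z)e^{E(1/2+it+u)}.\]
This gives
\begin{equation}\label{eq:Dsplit}
D(1/2+it)=H_t(0)R(z^t)+O\big(\eta^{-2}H_t^\sharp\Delta(z^t)\big).
\end{equation}

We need the distribution of $E$. Let $T/2\le t\le3T$ and $\sigma\in\{1/2,1/2\pm\eta\}$. By \eqref{eq:Eshort},
\[E(s)=\log\frac{L_{y_0}(s,f)}{L_{y_0}(s,z)}+S(s)+o(1),\qquad S(s)=\sum_{y_0<p\le y}\frac{f(p)-z(p)}{p^s}.\]
The first term is $O((\log\cL)^{0.3})$, so $S\ll\cL^{1/4}$ by \eqref{eq:Ebound}. If $y^m\le T$, the mean value theorem for Dirichlet polynomials \cite{MV} gives
\[\frac1T\int_{T/2}^{3T}|S|^{2m}\,dt\ll m!\Big(\sum_{p>y_0}p^{-1.94}\Big)^m\le\big(m(\log\cL)^{-9}\big)^m.\]
For $1/\log\cL\le u\ll\cL^{1/4}$ we may take $m=\lfloor u^2(\log\cL)^4\rfloor$. Consequently
\begin{equation}\label{eq:Stail}
\operatorname{meas}\{t\in[T/2,3T]:|S(s)|>u\}\ll Te^{-u^2(\log\cL)^4}
\end{equation}
for all $u\ge1/\log\cL$. Hence every fixed $L^q$ mean of $e^E$ over $[T/2,3T]$ is $\cL^{o(1)}$.

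The same is almost surely true of $L_y(s,z)$. Indeed, by \eqref{eq:euler} and Borel--Cantelli, its $q$th moment is $O(\cL^3)$ for every integer $q$, and we can apply H\"older's inequality with $q$ large. The range $|v|>T/2$ contributes $o(1)$ to $H_t^\sharp$. So $\|H_t^\sharp\|_q\le\cL^{o(1)}$ for every $q$. By Lemma~\ref{lem:Delta} and H\"older's inequality, the error term in \eqref{eq:Dsplit} has $2k$th moment $o(\cL^{k^2})$.

The main term in \eqref{eq:Dsplit} is $D_c(t)e^{S(1/2+it)+o(1)}$, where $c\in\mathcal C$ is given by $c(p)=f(p)/z(p)$ for $p\le y_0$. Where $|S|\le1/\log\cL$, it equals $(1+o(1))D_c(t)$. By \eqref{eq:Stail} the remaining set has measure $O(T/y)$. Its contribution to the $2k$th moment is $o(1)$, by H\"older's inequality, \eqref{eq:Stail} and Lemma~\ref{lem:ergodic}. We have shown that
\[\|D(1/2+it)-D_c(t)\|_{2k}^{2k}=o(\cM_k(N)).\]
Lemma~\ref{lem:ergodic} now gives
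\[\frac1T\int_T^{\theta T}|Z(t)|^{2k}\,dt=(\theta-1+o(1))\binom{2k}{k}\cM_k(T^A).\]
By monotonicity this holds uniformly for real $\theta\in[1,2]$. Since $\cM_k$ is slowly varying, summation over dyadic intervals yields
\begin{equation}\label{eq:Zmoment}
\frac1T\int_0^T|Z(t)|^{2k}\,dt\sim\binom{2k}{k}\cM_k(T^A)
\end{equation}
for every $k>0$, as $T\to\infty$ through all real values. For $U=0$ this is part (a).
\end{proof}

\section{Proof of Theorem~\ref{thm:KS}}\label{sec:KS}
We choose $U$ to be a sum of sparse peaks, with one family of peaks for each moment. In this section $T$ is real, $j$ and $k$ are positive integers, and $\|\cdot\|_q$ is the $L^q$ mean over $[0,T]$. Define $b_j\ge0$ by
\[b_j^{2j}\sqrt{\frac{\pi}{2j}}=c_j-\binom{2j}{j}a(j)\gamma(j)A^{j^2}.\]
For an integer $m_j\ge3$, let $\mathcal N_j=\{\lfloor m(\log m)^{j^2+j/2}\rfloor:m\ge m_j\}$ and
\[U_j(t)=b_j\sum_{n\in\mathcal N_j}(\log n)^{j+1/4}e^{-(t-n)^2}.\]
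The gaps in $\mathcal N_j$ tend to infinity, and its counting function is asymptotic to $T(\log T)^{-j^2-j/2}$. Hence, for fixed $q\ge1$,
\begin{equation}\label{eq:Uj}
\|U_j\|_q^q=(1+o(1))\,b_j^q\sqrt{\pi/q}\,(\log T)^{q(j+1/4)-j^2-j/2}.
\end{equation}
For $q=2k$ the exponent is $k^2-(k-j)^2+(k-j)/2$. This equals $k^2$ if $j=k$ and is at most $k^2-1/2$ otherwise.

As $m_j\to\infty$, the function $U_j$ decreases to zero locally uniformly on $\mathbb R$. Moreover, $|U_j(t+iv)|\le eU_j(t)$ for $|v|\le1$. We may therefore choose $m_j$ so large that
\[|U_j(t+iv)|\le2^{-j}e^{\sqrt{\log\tau}},\qquad\|U_j\|_{2k}\le2^{-j}(\log T)^{k/2-1/(8k)}\]
for all $|v|\le1$, all $T\ge3$ and all $k<j$. Then $U(1/2+it)=\sum_jU_j(t)$ defines a function to which Theorem~\ref{thm:construction} applies. The resulting $L$-function satisfies (b), (c), \eqref{eq:Z} and \eqref{eq:Zmoment}.

Fix $k$. The sum of the $U_j$ with $j\ne k$ has $L^{2k}$ mean $o((\log T)^{k/2})$, so we need only consider $Z+U_k$. By \eqref{eq:Zmoment}, \eqref{eq:CG} and \eqref{eq:Uj},
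\[\|Z\|_{2k}^{2k}+\|U_k\|_{2k}^{2k}\sim c_k(\log T)^{k^2}.\]
It remains to bound the cross terms. Let $0<\ell<2k$, and apply H\"older's inequality with
\[\frac1{q_1}=\frac1{2k}-\frac\varepsilon\ell,\qquad\frac1{q_2}=\frac1{2k}+\frac\varepsilon{2k-\ell}.\]
By \eqref{eq:Zmoment} and \eqref{eq:order} we have $\|Z\|_{q_1}\ll(\log T)^{q_1/4}$. With \eqref{eq:Uj} this gives
\[\frac1T\int_0^T|Z|^\ell U_k^{2k-\ell}\,dt\le\|Z\|_{q_1}^\ell\|U_k\|_{q_2}^{2k-\ell}\ll(\log T)^{k^2-\varepsilon k/2+O_k(\varepsilon^2)},\]
which is $o((\log T)^{k^2})$ for small $\varepsilon>0$. Thus $M_k(T;L)\sim c_k(\log T)^{k^2}$.

For the last assertion take $A=1000$. Dropping the conditions on the column sums shows that $\gamma(k)\le k!^{-k}$. Since $(j+k)!/j!\le4^kk!$ for $j<k$, we also have $g(k)\ge4^{-k^2}k!^{-k}$. Therefore
\[\binom{2k}{k}\gamma(k)A^{k^2}\le g(k)(16A)^{k^2},\]
and the choice $c_k=a(k)g(k)d^{k^2}$ is allowed when $d\ge16000$. \qed

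\end{document}
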